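\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{subsection}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\SSS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fM}{\mathfrak M}
\newcommand{\tS}{\tilde S}

\begin{document}

\title{chiral quantization of conical symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a conical symplectic resolution carries an asymptotic algebra of chiral differential operators if and only if its second Chern class vanishes, and that this happens if and only if it is the product of a Slodowy variety and a symplectic vector space. Up to a linear factor, the varieties on which affine W-algebras at the critical level are localized are therefore the only conical resolutions with a chiral quantization.
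\end{abstract}

\section{introduction}

\subsection{ }
A {\em conical symplectic resolution} is a smooth connected complex variety $Y$ with an algebraic symplectic form $\omega$ and a $\CC^*$-action, subject to three conditions: $\omega$ has weight $\ell>0$; the algebra $\CC[Y]$ is nonnegatively graded, with $\CC$ in degree $0$; and $\pi:Y\to X=\mathrm{Spec}\,\CC[Y]$ is projective and birational.

The basic example is the Springer resolution $T^*\cB\to\mathcal N$ of the nilpotent cone of a semisimple Lie algebra $\fg$. The preimage $\tS\subset T^*\cB$ of a Slodowy slice is another, called a {\em Slodowy variety}. Hypertoric varieties, quiver varieties and Hilbert schemes supply many more. All of them can be quantized \cite{BK}, and the resulting sheaves are the subject of a general Beilinson--Bernstein theory \cite{BPW}.

Vertex algebras appear when $Y$ is replaced with its jet scheme $J_\infty Y$. A cotangent bundle $T^*M$ is then quantized by chiral differential operators on $M$, which exist precisely when $ch_2(M)=0$ \cite{GMS}. Arakawa, Kuwabara and Malikov \cite{AKM} extended this notion to symplectic varieties that are not cotangent bundles, under the name of asymptotic algebras of chiral differential operators (ACDO). They constructed an ACDO on every Slodowy variety and identified its global sections with the centerless affine W-algebra at the critical level.

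One would like to know how far this theory extends. The later constructions for hypertoric varieties \cite{Ku,AFM}, Hilbert schemes \cite{AKMo} and quiver varieties \cite{CSYZ} adjoin Heisenberg fields or fermions, and so quantize something larger than $J_\infty Y$. Butson and Nair \cite{BN} have shown that for affine $Y$ the obstructions to quantizing $J_\infty Y$ lie in $H^4_{dR}(Y)$. To our knowledge, it has not been determined which conical resolutions carry an ACDO.

\subsection{ }
The purpose of this paper is to determine them.

\begin{mainthm}
For a conical symplectic resolution $Y$ the following are equivalent:

(i) $J_\infty Y$ carries an ACDO;

(ii) $c_2(Y)=0$ in $H^4(Y,\QQ)$;

(iii) $c_2(Y)$ has degree $0$ on every projective surface in $Y$;

(iv) $Y$ is isomorphic, as a symplectic variety, to $\tS\times\CC^{2m}$, where $\tS$ is a Slodowy variety of a semisimple Lie algebra $\fg$.
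\end{mainthm}

The implication (iv)$\Rightarrow$(i) is the construction of \cite{AKM}. The heart of the matter is (iii)$\Rightarrow$(iv), a characterization of the Springer resolution and its slices by a single characteristic class. No group action other than that of $\CC^*$ is assumed. The Lie algebra is read off from the exceptional divisors, and the map to $T^*\cB$ has to be constructed. In dimension $2$ the condition is empty, and the statement is the Brieskorn--Slodowy description of Kleinian singularities.

It follows that the extra fields in the constructions cited above cannot be avoided outside the Slodowy case. We do not address the uniqueness of the ACDO on a given $Y$.

\subsection{ }
Sect.~\ref{sec-prelim} collects the results we quote and shows that $c_2$ obstructs quantization, extending the anomaly of \cite{GMS}. In sect.~\ref{sec-div} we deduce from (iii) that every exceptional divisor is a smooth $\PP^1$-bundle. In sect.~\ref{sec-slod} these divisors are assembled into a nilpotent Higgs bundle, which turns out to define a smooth map to a Slodowy variety. The Main Theorem is proved in sect.~\ref{main-result}, and sect.~\ref{example} applies it to cotangent bundles.

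The closest earlier result is the characterization of flag varieties by their $\PP^1$-fibrations, due to Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW}; from it we take the idea of moving curves along such fibrations. Families of curves on exceptional divisors of symplectic contractions were studied in \cite{W,AW}. Our computations with line bundles imitate those of Demazure and Broer \cite{Br}. Principal bundles were built from configurations of $(-2)$-curves on surfaces in \cite{CL}.

\section{conical resolutions and the anomaly}
\label{sec-prelim}

\subsection{Set-up}
\label{setup}

\subsubsection{ }
Let $\dim Y=2n$, let $0\in X$ be the vertex, and put $Z=\pi^{-1}(0)$. A nonempty closed $\CC^*$-stable subset of $Y$ meets $Z$. A smooth connected symplectic variety, with form of weight $\ell$, that is equivariantly projective and generically finite over $X$ is again a conical symplectic resolution. We shall use the following results.

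(a) \cite{Ka,W} $X$ has canonical singularities and finitely many symplectic leaves. Each exceptional prime divisor dominates the closure of a leaf of codimension $2$. Along such a leaf $\pi$ is, locally analytically, the minimal resolution of a Kleinian singularity times a ball. If a smooth variety $T$ maps to $Y$, then the tangent vectors to a general fiber of $T\to X$ lie in the kernel of the pull-back of $\omega$. The same holds for any birational contraction $Y\to Y'$ in place of $\pi$.

(b) \cite{KM} A $\pi$-nef line bundle has no higher cohomology. The cone of curves of $Y/X$ is polyhedral, and its extremal rays can be contracted.

(c) $Z$ is rationally chain connected \cite{HM}. A resolution of the underlying variety of a klt pair induces an isomorphism of fundamental groups \cite{Ta}. Hence $Y$, and the homotopy equivalent $Z$, are simply connected.

(d) \cite{N1} $Y$ is the central fiber of a smooth family $\cY\to\CC$ whose Kodaira--Spencer class in $H^1(T_Y)=H^1(\Omega^1_Y)$ is $c_1$ of a $\pi$-ample line bundle.

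(e) A projective symplectic resolution of an isolated symplectic singularity of dimension $2c\geq4$ is isomorphic, near its exceptional fiber, to $T^*\PP^c$ near the zero section. See \cite[Theorem 8.3]{CMS}, \cite{WW} for $c=2$, and \cite[Theorem 1.1]{LL} for the local form stated here.

(f) \cite{GKPT} A vector bundle on $Y$ is a pull-back from $X$ if it is semistable of degree $0$ on every smooth projective curve that maps to a fiber of $\pi$.

\begin{lem}
\label{no-involution}
Let $T\to Y$ be an equivariant projective birational morphism from a variety $T$. No involution of $T$ that commutes with $\CC^*$ acts freely.
\end{lem}

{\em Proof.} A free involution $\iota$ would lift to a free involution of an equivariant resolution $T'$. Then $T'/\iota$ is a resolution of the cone $X/\iota$, which underlies a klt pair. By (c), $T'/\iota$ is simply connected, a contradiction. \hfill$\qed$

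\subsection{The anomaly}

\subsubsection{ }
An ACDO has, by definition, a lattice $\cA$: a sheaf of $\hbar$-adic vertex algebras on $J_\infty Y$ such that $\cA/\hbar\cA\cong\cO_{J_\infty Y}$ as vertex Poisson algebras. This is all we shall use.

\begin{thm}
\label{anomaly}
If a smooth symplectic variety $Y$ admits such an $\cA$, then $ch_2(T_Y)=0$ in $H^2(Y,\Omega^2_Y)$.
\end{thm}

{\em Proof.} Push all sheaves forward along the affine map $J_\infty Y\to Y$. The sheaf $\cO_{J_\infty Y}$ is graded, with $\cO_Y$ in degree $0$ and $\Omega^1_Y$ in degree $1$. Take the preimage of $\cO_Y$ in $\cA/\hbar^2$ and divide it by $\hbar$ times the components of degree $\neq1$. This gives an extension $0\to\Omega^1_Y\to\cW\to\cO_Y\to0$ with product $_{(-1)}$. Skew-symmetry and quasi-associativity read
\[
ab-ba=d\{a,b\},\qquad (ab)c-a(bc)=\{b,c\}da+\{a,c\}db .
\]
Therefore $a\circ b=\frac12(ab+ba)$ has associator
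\[
\tfrac12\{b,c\}da+\{a,c\}db+\tfrac12\{a,b\}dc .
\]

On an affine open $U$ choose a torsion-free symplectic connection $\nabla_U$. Denote covariant derivatives by lower indices and the Poisson tensor by $\omega^{ij}$, and put
\[
m_U(a,b)=\tfrac12\,\omega^{ij}(a_{ik}b_j+b_{ik}a_j)\,dx^k .
\]
By the Leibniz rule, $ab+m_U(a,b)$ has the same associator. Symmetric Hochschild 2-cocycles of a smooth algebra are coboundaries. So there is a splitting $\sigma_U$ of $\cW(U)\to\cO(U)$ with $\sigma_U(a)\circ\sigma_U(b)=\sigma_U(ab)+m_U(a,b)$. Such splittings form a torsor over derivations, and hence extend uniquely to smaller affine open sets.

On $U\cap V$ the tensor $\Gamma_{UV}=\nabla_V-\nabla_U$ is totally symmetric once its indices are raised by $\omega$, and $(m_V-m_U)(a,b)=-(\Gamma_{UV})^{lj}_k\,a_lb_j\,dx^k$. Consequently
\[
(\sigma_V-\sigma_U)(a)=\tfrac12(\Gamma_{UV})^{lj}_k(\nabla_U^2a)_{lj}\,dx^k+D_{UV}(a),
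\]
where $D_{UV}$ is a derivation. The cocycle identity for $\sigma_V-\sigma_U$ says that $\frac12(\Gamma_{VW})^{lj}_k(\Gamma_{UV})^r_{lj}$ is the \v Cech coboundary of $D$. Lower the index $r$ and antisymmetrize in $r,k$. We find that $\mathrm{tr}(\Gamma_{UV}\wedge\Gamma_{VW})$ is a coboundary, and this cocycle represents a nonzero multiple of $ch_2(T_Y)$. \hfill$\qed$

\medskip
Since $ch_2(T_Y)=-c_2(Y)$, each of conditions (i) and (ii) implies (iii).

\section{exceptional divisors}
\label{sec-div}

{\em In this section and in sects.~\ref{higgs} and \ref{descent} we assume that $Y$ satisfies (iii).} Let $E_i$, $i\in I$, be the exceptional prime divisors of $\pi$.

\subsection{Rational curves}

\begin{lem}
\label{no-small}
Every extremal contraction $Y\to Y'$ over $X$ is divisorial.
\end{lem}

{\em Proof.} Otherwise, by (a), the singular locus of $Y'$ has codimension at least $4$. At a general point $\eta$ of one of its components, choose functions $z_r$ on $Y'$ that restrict to coordinates on that component. The matrix $\{z_r,z_s\}$ is invertible at $\eta$. So near $\eta$ the equations $z_r=0$ define an isolated symplectic singularity of dimension $2c\geq4$. Its preimage in $Y$ is a symplectic submanifold with trivial normal bundle. By (e), $Y$ contains a $\PP^c$ on which $ch_2(T_Y)=2ch_2(\PP^c)\neq0$. This contradicts (iii). \hfill$\qed$

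\begin{thm}
\label{families}
For each $i$ there are a conical symplectic resolution $(M_i,\sigma)$, a $\PP^1$-bundle $p:P_i\to M_i$, and a finite unramified map $\nu:P_i\to Y$, birational onto $E_i$, such that $\nu^*\omega=p^*\sigma$. On every fiber of $p$,
\begin{equation}
\label{splitting}
\nu^*T_Y\cong\cO(2)\oplus\cO^{2n-2}\oplus\cO(-2).
\end{equation}
The form $\omega$ identifies the normal bundle of $\nu$ with $K_{P_i/M_i}$.
\end{thm}

{\em Proof.} Over its leaf, $E_i$ is swept out by an irreducible family of $(-2)$-curves $C$, of dimension $d=2n-2$. Let $\fM$ be the stack of genus $0$ stable maps to $\cY$, see (d), and let $M\subset\fM$ be the reduced closure of this family. The curves $C$ satisfy (\ref{splitting}), and the Kodaira--Spencer class is nonzero on them, so $H^1(T_\cY|_C)=0$. Thus at the points of $M$ over the leaf, $\fM$ is smooth and equal to $M$, and $\omega$ descends to a symplectic form $\sigma$. Pulling $\omega$ back along local sections of the universal curve extends $\sigma$, locally, to a K\"ahler 2-form on $M$.

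The obstruction theory of $\fM$ is locally a map of vector bundles $F^{-1}\to F^0$, of ranks $r$ and $r+d$, with cokernel $\Omega^1_\fM$. Put $K^{vir}=\det F^0\otimes(\det F^{-1})^{-1}$. Lift $\sigma^{n-1}$ to $\Lambda^dF^0$ and wedge it with $\Lambda^rF^{-1}$. The result is a section $\vartheta$ of $K^{vir}|_M$. It is independent of all choices, because it is so generically and $M$ is reduced. It is nonzero at a point exactly when $\fM$ is unobstructed and $\sigma$ is nondegenerate there.

The canonical class of the stack of genus $0$ prestable curves is $-2\delta$, where $\delta$ is the divisor of nodal curves. Since $c_1(T_\cY)=0$, the Grothendieck--Riemann--Roch formula gives (cf.\ \cite{dJS})
\[
c_1(K^{vir})=-p_*\nu^*ch_2(T_\cY)-2\delta ,
\]
where $p$ and $\nu$ denote the universal curve and map. By (iii), the effective divisor $\mathrm{div}(\vartheta)+2\delta$ has degree $0$ on every complete curve in $M$. It lies over the boundary of the leaf, which has codimension at least $2$ in $\pi(E_i)$. The negativity lemma \cite[3.39]{KM}, applied to the normalized coarse space of $M$, shows that this divisor is empty.

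So $M$ is smooth, symplectic and open in $\fM$, it parametrizes maps from $\PP^1$, and $\nu^*\omega=p^*\sigma$. On each fiber, the deformations of the map span a symplectic subbundle $\cO^d\subset\nu^*T_Y$. Its orthogonal complement $\cO(k)\oplus\cO(-k)$ receives a nonzero map from $T_{\PP^1}$, so $k\geq2$. Now $h^0(\nu^*T_Y)=d+3$ forces $k=2$. Hence $\nu$ is an immersion, the maps have no automorphisms, and the theorem follows with $M_i=M$. \hfill$\qed$

\subsection{Sheets}

\subsubsection{ }
Let $\cP=\bigsqcup P_i$. We call $a\in P_i$ a {\em sheet of type $i$ at} $\nu(a)$, since it determines a smooth local branch of $E_i$. Let $C_a$ be the fiber of $p$ through $a$, and $T_a\subset\nu^*T_Y$ its tangent direction. The form $\omega$ identifies $T_a$ with the conormal direction of the sheet. We write $C_i$ for any fiber of type $i$.

The space of pairs $(a,c)$ of distinct sheets at the same point is finite and unramified over $\cP$, by the first projection. A connected component $\beta$ of the preimage of $C_a$ is therefore either a point or a copy of $C_a$; in the second case we call it a {\em lift}. Near $\beta$, the space of pairs is an effective divisor in a tubular neighborhood of $C_a$ in $\cP$. Let $d(\beta)\geq0$ be its degree on $C_a$. For a lift this is the degree of the normal bundle of the sheet $c$. If $a$ has type $i$, then
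\begin{equation}
\label{degrees}
E_j\cdot C_a=-2\delta_{ij}+\sum_{\beta\text{ of type }j}d(\beta).
\end{equation}

Call a pair in $\beta$ {\em orthogonal} if $d(\beta)=0$, and {\em adjacent} otherwise. In the orthogonal case the divisor is a union of fibers of $p$. We can then {\em move along $C_a$ and carry $c$ along}.

\begin{lem}
\label{orthogonal}
(i) Orthogonality is a symmetric, open and closed condition.

(ii) Pairwise orthogonal sheets cross normally.

(iii) If $\cD$ is a connected component of the space of orthogonal pairs, then $\dim\pi(\cD)=2n-4$, and the transposition of pairs does not map $\cD$ to itself.
\end{lem}

{\em Proof.} (i) Openness is clear. Closedness holds because lifts specialize to lifts of the same normal degree.

Let $(a,c)$ be orthogonal. Along $C_a$, the line bundle $T_c$ is trivial and lies in $T_a^\perp$. It is not equal to $T_a\cong\cO(2)$, so it spans a constant nonzero direction in the trivial bundle $T_a^\perp/T_a$. Hence the two sheets meet transversally in a coisotropic submanifold with characteristic distribution $T_a\oplus T_c$.

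It follows that $C_c$ lifts to the sheet $a$. Let $F$ be the Hirzebruch surface swept out by the fibers of $p$ along this lift. It is tangent to $T_a\oplus T_c$, so it lifts to the sheet $c$, where $p$ maps it onto a curve without contracting $C_a$. Thus $F=\PP^1\times\PP^1$, with rulings $C_a$ and $C_c$. The normal bundle of the sheet $a$ has degree $-(C_c^2)_F=0$ on $C_c$, so $(c,a)$ is orthogonal.

(ii) Take a shortest linear relation between the directions of pairwise orthogonal sheets $a,c_1,\ldots,c_k$. The part of it that involves the $c_r$ extends along $C_a$ to a section of $T_a\cong\cO(2)$, because the $T_{c_r}$ are constant modulo $T_a$. At a zero of this section we obtain a shorter relation, a contradiction.

(iii) $\cD$ is smooth, and the leaves of its characteristic foliation are the surfaces $F$. They are compact and simply connected, so they are the fibers of a smooth map onto a symplectic variety of dimension $2n-4$. By (a) this variety is generically finite over $X$. If the transposition preserved $\cD$, it would act freely on this variety, since every automorphism of $\PP^1\times\PP^1$ has a fixed point. That contradicts Lemma~\ref{no-involution}. \hfill$\qed$

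\begin{lem}
\label{cartan}
Distinct sheets of the same type are orthogonal, and $(-E_j\cdot C_i)$ is the Cartan matrix of a semisimple Lie algebra $\fg$. The classes $C_i$ generate the cone of curves of $Y/X$.
\end{lem}

{\em Proof.} Cut $X$ down to a surface by general hyperplanes. The preimage of this surface meets $E_i$ in $n_i>0$ curves of type $i$. So the matrix $(n_i\,E_j\cdot C_i)$ is symmetric and negative definite. By (\ref{degrees}), its off-diagonal entries are nonnegative, and $E_i\cdot C_i$ is $-2$ or $-1$.

Suppose $E_i\cdot C_i=-1$. Then the adjacent pairs of type $(i,i)$ form a divisor of relative degree $1$ in $P_i$. Exactly one of its components dominates $\pi(E_i)$. That component is birational to $M_i$, and the transposition acts on it freely, contrary to Lemma~\ref{no-involution}.

The last assertion follows from (b) and Lemma~\ref{no-small}. \hfill$\qed$

\subsubsection{ }
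Let $\alpha_i$ be the simple roots of $\fg$, with $\langle\alpha_j,\alpha_i^\vee\rangle=-E_j\cdot C_i$. For $\lambda=\sum m_j\alpha_j$ put $L_\lambda=\cO(-\sum m_jE_j)$. This line bundle has degree $\langle\lambda,\alpha_i^\vee\rangle$ on $C_i$. It is $\pi$-nef if $\lambda$ is dominant, and $L_{2\rho}$ is $\pi$-ample. Roots of simply laced components of $\fg$ count as short.

\begin{lem}
\label{chains}
Any two points of $Z$ are joined by a chain of curves $\nu(C_a)$.
\end{lem}

{\em Proof.} By (c) it suffices to join two points of a rational curve $R:\PP^1\to Z$. We use induction on its $L_{2\rho}$-degree. Since this degree is positive, $E_i\cdot R<0$ for some $i$. So $R$ has a lift to $P_i$ on which $K_{P_i/M_i}$ has negative degree.

If this lift lies in a fiber of $p$, we are done. Otherwise it is a section of positive self-intersection of the Hirzebruch surface obtained by pulling back $P_i$. The minimal section has smaller degree, and it is joined to every point of $R$ by a fiber. \hfill$\qed$

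\subsection{Smoothness}

\begin{thm}
\label{smooth}
Each $\nu:P_i\to Y$ is a closed embedding. Thus $E_i$ is a smooth $\PP^1$-bundle over $M_i$.
\end{thm}

The proof occupies the rest of this section. Let $\Sigma_k$ be the space of ordered $k$-tuples of distinct sheets of type $i$ at one point. We must show that $\Sigma_2$ is empty.

\subsubsection{ }
\label{vanishing}
By Lemmas~\ref{orthogonal} and \ref{cartan}, $E_i$ has normal crossings. So $\cO_{E_i}$ is resolved by the direct images of the alternating parts of the sheaves $\cO_{\Sigma_k}$, $k\geq1$. Each $\Sigma_k$ is a $\PP^1$-bundle with fibers of type $i$. Hence $H^\bullet(E_i,L_\lambda)=0$ if $\langle\lambda,\alpha_i^\vee\rangle=-1$. The exact sequence
\begin{equation}
\label{restriction}
0\to L_{\lambda+\alpha_i}\to L_\lambda\to L_\lambda|_{E_i}\to0
\end{equation}
then gives $H^\bullet(L_\lambda)=H^\bullet(L_{\lambda+\alpha_i})$. Steps of this kind lead from any short positive root to a dominant one. By (b),
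\begin{equation}
\label{short-vanishing}
H^{>0}(Y,L_\alpha)=0\quad\text{for every short positive root }\alpha .
\end{equation}

Note also that $H^1(E_i,\cO)=H^2(Y,L_{\alpha_i})$. Whenever this group vanishes, the sequence
\begin{equation}
\label{mv}
\CC[M_i]=\CC[P_i]\to\CC[\Sigma_2]^{alt}\to\CC[\Sigma_3]^{alt}
\end{equation}
is exact in the middle.

\subsubsection{Short roots.}
\label{short}
Let $\alpha_i$ be short. In this subsection we consider only sheets whose types lie in the connected component of $i$ in the Dynkin diagram, unless stated otherwise. Regard this component as a tree rooted at $i$. If $j\neq i$ has parent $j'$, then $E_{j'}\cdot C_j=1$. So along the curve of a sheet $a$ of type $j$ there is exactly one adjacent component of type $j'$. We call its sheets the {\em parents} of $a$.

The adjacent pairs of type $(j,j')$ form a divisor of relative degree $1$ in $P_j$, and the ring of functions of this divisor is $\CC[M_j]$. By induction on depth we obtain a map $\kappa$ from the space of sheets to $\mathrm{Spec}\,\CC[M_i]$. It is the natural map on $P_i$, it is constant on complete curves, and it takes equal values on adjacent sheets.

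Call two sheets $a,c$ at one point {\em linked} if $\kappa(a')=\kappa(c')$ on the whole connected component of $\cP\times_Y\cP$ that contains $(a,c)$. Call them {\em independent} otherwise. Independent sheets are orthogonal. We make three claims.

(1) {\em Let $a,c$ be independent. Carry $c$ along $C_a$ to a point where there is a sheet $b$ adjacent to $a$. Then $b,c$ are independent.} Indeed, the component of $(a,c)$ is smooth, so there are nearby pairs $(a',c')$ with $\kappa(a')\neq\kappa(c')$. The divisor defined by $b$ has positive degree, so it meets $C_{a'}$, in a sheet $b'$ say. Then $\kappa(b')=\kappa(a')\neq\kappa(c')$.

(2) {\em Distinct sheets of type $i$ are independent.} Let $\cD$ be a component of $\Sigma_2$. By Lemma~\ref{orthogonal}, $\dim\pi(\cD)=2n-4$, whereas $\dim\pi(\Sigma_3)\leq2n-6$. Choose $h\in\CC[X]$ that vanishes on $\pi(\Sigma_3)$ but not on $\pi(\cD)$. Consider the function equal to $h$ on $\cD$, to $-h$ on the transpose of $\cD$, and to $0$ elsewhere. By (\ref{short-vanishing}) and (\ref{mv}) it has the form $g(a)-g(c)$ with $g\in\CC[M_i]$. This proves the claim.

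(3) {\em Linkage is transitive.} Take a counterexample of least total depth, with $b$ linked to both $a$ and $c$, and $a,c$ independent. By (1) the three sheets are pairwise orthogonal. By (2) one of them is not of type $i$. Move along its curve, carrying the other two, and replace it with a parent. By (1), applied in both directions, we obtain a smaller counterexample.

Now let $\mathcal F(y)$ be the set of linkage classes of sheets at $y$. Along a curve $C_a$ of any type in $I$, every class that does not contain $a$ is carried along. So $|\mathcal F(y)|$ is constant on $Z$, by Lemma~\ref{chains}. For $y'$ near $y$, the sheets at $y'$ are among the sheets at $y$, and this gives an injection $\mathcal F(y')\to\mathcal F(y)$. Therefore $\mathcal F$ is a local system on $Z$, and it is trivial by (c).

The preimage of $Z$ in $P_i$ is connected, because $M_i$ is a conical resolution. So any two sheets of type $i$ at a point of $Z$ are linked, and by (2) they coincide. Since $\Sigma_2$ is closed and $\CC^*$-stable, it is empty.

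\subsubsection{Long roots.}
\label{long}
If $E_j$ is a smooth $\PP^1$-bundle and $\langle\lambda,\alpha_j^\vee\rangle=-m\leq-2$, then relative duality gives Demazure's isomorphism
\begin{equation}
\label{demazure}
H^q(E_j,L_\lambda)\cong H^{q-1}(E_j,L_{\lambda+(m-1)\alpha_j}).
\end{equation}

Let $\alpha$ be a long positive root with $\langle\alpha,\alpha_j^\vee\rangle=-m<0$. We claim that $H^2(L_\alpha)\cong H^2(L_{\alpha+m\alpha_j})$. For $m=1$ this was shown in sect.~\ref{vanishing}. For $m\geq2$ the roots $\alpha_j$, $\alpha+\alpha_j$ and $\alpha+(m-1)\alpha_j$ are short, and the claim follows from (\ref{restriction}), (\ref{short-vanishing}) and (\ref{demazure}). Ascending to the highest root, we obtain $H^2(L_\alpha)=0$. So (\ref{mv}) is exact for every $i$.

Suppose that $\Sigma_3$ is empty. Then (\ref{mv}) in degree $0$ shows that $\Sigma_2$ has no nonzero alternating locally constant function. By Lemma~\ref{orthogonal}(iii), $\Sigma_2$ is empty.

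It remains to bound the number $k$ of sheets of a long type $i$ at one point. Root the diagram at the short end of the multiple bond. If the parent type is long, a parent of one of our sheets is orthogonal to the others, since it has only one adjacent component of type $i$. Replacing the sheets with parents one at a time, we obtain $k$ distinct sheets of the parent type. So we may assume that the parent type is short.

In that case {\em a long sheet and a sheet $b$ of the parent type at the same point are always adjacent}. Otherwise we could carry $b$ to a parent of the long sheet, contradicting sect.~\ref{short}. Now move our $k$ sheets to a parent $b$ of one of them. They lie in distinct adjacent components along $C_b$, so $k\leq E_i\cdot C_b$. Thus $\Sigma_3$ is empty except possibly in type $G_2$.

\subsubsection{Type $G_2$.}
Denote the two types by $s$ and $l$, so that $E_l\cdot C_s=3$ and $E_s\cdot C_l=1$. Suppose that there is a {\em triple point}, that is, a point with three long sheets.

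Call a short curve {\em split} if there are three long components along it; each then has degree $1$. Every short curve through a triple point is split. The non-split curves form a divisor $\Delta\subset M_s$, locally the zero set of the discriminants of the components.

We shall show that every short curve in $Z$ is split, so that $\Delta$ is empty. Then the Stein factorization of the space of adjacent pairs of type $(l,s)$ is an \'etale triple cover of $M_s$, and this cover is trivial by (c). But that space is a divisor of relative degree $1$ in $P_l$, hence connected. This contradiction will finish the proof.

Let $C_b$ be split, and let $a$ be a long sheet at a point of $C_b$. The following conditions are equivalent: the component of $a$ is a lift; $\omega(T_a,T_b)=0$; and $C_a\subset E_s$. Suppose that they hold, and let $\Gamma_a$ be the image of $C_a$ in $M_s$.

The surface $F$ ruled by the short curves that meet $C_a$ then lifts to the sheet $a$. It is the blow-up of $\PP^2$ at a point, with exceptional curve $C_a$. The remaining long sheets are cut out by a section of a line bundle of degree $2$ on the rulings and degree $0$ on $C_a$, that is, by a quadratic form on $\PP^2$. Its discriminant along the rulings has degree $2$ on $\Gamma_a$. We claim:
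\begin{equation}
\label{triple}
\text{if $C_b$ contains a triple point, then }\Gamma_a\cap\Delta=\emptyset .
\end{equation}
Indeed, near $C_b$ the discriminant is the square of the resultant of the other two components, and it vanishes at $C_b$. If it is not identically zero, it has no other zero, and all the rulings are split. If it is identically zero, then all nearby rulings contain a triple point, and by closedness so do all rulings.

Call $C_b$ {\em good} if it is split and one of the following holds: it contains a triple point, or one of its components is a lift whose sheets $a$ satisfy $\Gamma_a\cap\Delta=\emptyset$. The last condition says that $\Delta\cdot\Gamma_a=0$, so it does not depend on the choice of $a$ in the lift. A split curve with two lifts contains a triple point. Together with (\ref{triple}) this shows that {\em if a long curve contained in $E_s$ meets a good curve, then all short curves that meet it are good}.

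For $y\in Z$ with exactly $k$ long sheets, let $\Pi_y\cong(\PP^1)^k$ be swept out by the long curves through $y$. The line bundle $\cO(E_s)$ has degree $(1,\ldots,1)$ on $\Pi_y$. If one short curve meeting $\Pi_y$ is good, then all of them are. This is clear for $k=3$ and for $k\leq1$. For $k=2$, goodness forces one of the two sheets to lie in a lift, so the preimage of $E_s$ in $\Pi_y$ is a connected union of long curves.

Consider the set of $y\in Z$ such that $\Pi_y$ meets a good curve. It is nonempty, since $Z$ contains a triple point. We have shown that it is stable under motion along curves of types $s$ and $l$. It is also stable along curves of the other types, because these are orthogonal to all the sheets involved and carry the whole configuration along. By Lemma~\ref{chains} it is all of $Z$. So every short curve in $Z$ is split, and Theorem~\ref{smooth} is proved. \hfill$\qed$

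\section{Slodowy varieties}
\label{sec-slod}

Let $G$ be the adjoint group of $\fg$. Let $B$ be the Borel subgroup whose nilradical $\fn$ has the negative roots, and let $Q_i\supset B$ be the minimal parabolic subgroups. Put $\cB=G/B$, and denote the Springer fiber of $x$ by $\cB_x$.

Any two points of $\cB_x$ are joined by a chain of lines of simple types contained in $\cB_x$ \cite{Sp}. The line of type $i$ through $B\in\cB_x$ lies in $\cB_x$ if and only if the $(-\alpha_i)$-component of $x$ vanishes.

\subsection{A Higgs bundle}
\label{higgs}

\subsubsection{ }
Linearize $L_{-\alpha_i}=\cO(E_i)$ so that the isomorphism $L_{-\alpha_i}|_{E_i}\cong K_{E_i/M_i}$ is $\CC^*$-equivariant, and extend this multiplicatively to all $L_\lambda$. The canonical section $s_i$ then has weight $\ell$. By (\ref{restriction}),
\[
H^0(L_{-\alpha_i})=\CC[X]s_i,\qquad H^1(L_{-\alpha_i})=\CC[M_i]e_i,\qquad H^{\geq2}(L_{-\alpha_i})=0,
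\]
where $e_i$ is the class of weight $0$ that has trace $1$ on each $C_i$.

\begin{lem}
\label{weights}
Let $\alpha$ be a positive root that is not simple. All weights of $H^\bullet(L_{-\alpha})$ are at least $\ell$, and $H^0(L_{-\alpha})_\ell=0$. If $\alpha$ has height at least $3$, then $H^1(L_{-\alpha})_\ell=0$. If $\alpha=\alpha_i+\alpha_j$, then $H^1(L_{-\alpha})_\ell$ is one-dimensional, and both $s_je_i$ and $s_ie_j$ are nonzero.
\end{lem}

{\em Proof.} Let $\alpha=\alpha_i+\alpha_j$. For one of the two orderings of $i,j$, multiplication by $s_j$ is an isomorphism $H^\bullet(L_{-\alpha_i})\to H^\bullet(L_{-\alpha})$, by sect.~\ref{vanishing}.

To see that $s_je_i\neq0$ for both orderings, restrict it to the resolved Kleinian slice at a general point of $\pi(E_i)$. Let $D$ be the curve cut out there by $E_i+E_j$. The image of $s_je_i$ in $H^1(D,K_D)$ has trace equal to the number of components of $D$ of type $i$, which is nonzero.

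For height at least $3$ we use induction. Choose $j$ with $m=\langle\alpha,\alpha_j^\vee\rangle>0$. The root $\alpha-\alpha_j$ is not simple, so the first term of (\ref{restriction}), with $\lambda=-\alpha$, contributes only weights at least $2\ell$. If $m=1$, the last term contributes nothing.

Let $m\geq2$, and put $\alpha'=\alpha-m\alpha_j$, a positive root. By (\ref{demazure}) the last term contributes $H^{\bullet-1}(E_j,L_{-\alpha'-\alpha_j})$. This is computed by the cone of
\[
s_j:R\Gamma(L_{-\alpha'})\to R\Gamma(L_{-\alpha'-\alpha_j}),
\]
so its weights are at least $\ell$. Moreover $H^0(E_j,L_{-\alpha'-\alpha_j})_\ell$ is the kernel of $s_j$ on $H^1(L_{-\alpha'})_0$. This kernel is zero: by induction if $\alpha'$ is not simple, and by the previous paragraph if it is. \hfill$\qed$

\begin{thm}
\label{higgs-bundle}
There is a $\CC^*$-equivariant $B$-torsor $\cE$ on $Y$ whose associated line bundles are the $L_\lambda$, together with a section $x$ of $\fn_\cE$ of weight $\ell$, such that:

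(i) the $(-\alpha_i)$-component of $x$ is a nonzero multiple of $s_i$;

(ii) the $Q_i$-torsor induced from $\cE|_{E_i}$, and the section $x$, descend to $M_i$, and $\cE$ identifies $E_i$ with the associated $Q_i/B$-bundle.
\end{thm}

{\em Proof.} Filter $\fn$ by height. The $L_{\alpha_i}$ and the classes $e_i$ define an equivariant torsor over the quotient of $B$ by the roots of height at least $2$. The obstructions to lifting it, one height at a time, lie in the groups $H^2(L_{-\alpha})_0$. These vanish, and we obtain $\cE$.

Next we lift a section $(c_is_i)$ of $\bigoplus L_{-\alpha_i}$ to $\fn_\cE$, where the $c_i$ are constants. The obstruction at the root $\alpha_i+\alpha_j$ is a nonzero multiple of $c_js_je_i-c_is_ie_j$. The Dynkin diagram has no cycles, so by Lemma~\ref{weights} we can choose nonzero $c_i$ that annihilate all these obstructions. The remaining ones lie in the groups $H^1(L_{-\alpha})_\ell=0$ with $\alpha$ of height at least $3$.

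Finally, $e_i$ is nonzero on each curve $C_i$. So the image of $\cE|_{C_i}$ in the Levi quotient of $Q_i$ is the tautological Borel torsor on $Q_i/B=\PP^1$, and the torsor it induces over the Levi quotient is trivial. Since $H^1(\PP^1,\cO)=0$, the $Q_i$-torsor is trivial on $C_i$ too. This gives (ii). \hfill$\qed$

\subsection{Descent}
\label{descent}

\subsubsection{ }
Let $\cE_G$ be the induced $G$-torsor. Let $D$ be a smooth projective curve. We say that two maps $h,h':D\to Y$ differ by a {\em move} if both land in one $E_i$ and $ph=ph'$. A move identifies the pull-backs of $(\cE_G,x)$, and it does not change $\pi h$.

\begin{lem}
\label{moving}
Let $h$ map $D$ to a fiber of $\pi$, and let $\tau$ be a $B$-reduction of $h^*\cE_G$ whose nilradical contains $x$. After passing to a finite cover of $D$, there is a sequence of moves from $h$ to a map $h'$ with $h'^*\cE=\tau$.
\end{lem}

{\em Proof.} Over the algebraic closure of $\CC(D)$, the reductions $h^*\cE$ and $\tau$ are two points of one Springer fiber. Join them by a chain of lines. After a finite cover, the vertices of this chain are reductions defined over all of $D$. If the first line has type $i$, then $h$ lands in $E_i$, by Theorem~\ref{higgs-bundle}(i). By Theorem~\ref{higgs-bundle}(ii) the next vertex then defines a move. Continue by induction. \hfill$\qed$

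\begin{lem}
\label{to-slodowy}
There are a nilpotent $f\in\fg$, a $\CC^*$-action on its Slodowy variety $\tS$ for which the symplectic form has weight $\ell$, and an equivariant map $\psi:Y\to\tS$ along which $(\cE,x)$ is pulled back from $T^*\cB$. The map $\psi$ covers a map $x:X\to\fg$ with $x(0)=f$. It sends each fiber $\pi^{-1}(\xi)$ finitely onto $\cB_{x(\xi)}$.
\end{lem}

{\em Proof.} Let $h$ map $D$ to a fiber of $\pi$, and suppose that the adjoint bundle of $h^*\cE_G$ is not semistable. In its Harder--Narasimhan filtration, the part of slope $\geq0$ is a bundle of parabolic subalgebras $\mathfrak q$, whose nilradical $\mathfrak u$ has positive degree \cite{AB}. The section $x$ lies in $\mathfrak q$. After a finite cover, choose a Borel subalgebra bundle in $\mathfrak q$ that contains $x$. Lemma~\ref{moving} gives a map $h'$ with $\det\mathfrak u=h'^*L_{-\lambda}$ for a dominant $\lambda$. This contradicts the nefness of $L_\lambda$.

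By (f), the adjoint bundle descends to $X$. Since $\pi_*\cO_Y=\cO_X$, so do its bracket, the torsor $\cE_G$, the $\CC^*$-action and the section $x$.

Choose a point $q$ of the descended torsor over $0$. The group $\CC^*$ acts on $q$ through a cocharacter $\gamma$ of $G$. Twist the action on the torsor by $\gamma$, so that $q$ is fixed. Then $x$ is an equivariant map from the torsor to $\fg$, where $t$ acts on $\fg$ by $t^\ell\mathrm{Ad}\,\gamma(t)$. Put $f=x(q)$, and complete $f$ to an $sl_2$-triple of eigenvectors of $\gamma$. The corresponding Slodowy slice $\SSS$ is $\CC^*$-stable.

The map $G\times\SSS\to\fg$ is smooth, so $x^{-1}(\SSS)$ is smooth over $X$. It has an equivariant section through $q$. Indeed, such a section exists over each infinitesimal neighborhood of $0$, compatibly, by smoothness and the reductivity of $\CC^*$. The limit is algebraic because $\CC[X]$ is positively graded. This section trivializes $\cE_G$, and $(\cE,x)$ becomes the required map $\psi$.

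Since $L_{2\rho}$ is $\pi$-ample and pulled back along $\psi$, the map $\psi$ is finite on the fibers of $\pi$. By Theorem~\ref{higgs-bundle}, the image of $\pi^{-1}(\xi)$ contains every line of simple type in $\cB_{x(\xi)}$ that it meets. So this image is the whole Springer fiber. \hfill$\qed$

\begin{lem}
\label{trivial}
(i) A $\CC^*$-equivariant vector bundle on $Y$ that is trivial on all the curves $C_a$ has a basis of homogeneous sections.

(ii) Every regular 1-form on $Y$ vanishes on the smooth locus of each component of $Z$.
\end{lem}

{\em Proof.} Let $h$ map $D$ to a fiber of $\pi$. The torsor $h^*\cE_G$ is now trivial and $x$ is constant, so we may apply Lemma~\ref{moving} to a constant $\tau$. Then $\psi h'$ is constant, and hence so is $h'$.

A bundle as in (i), restricted to $E_i$, is a pull-back from $M_i$. The same is true of any 1-form on $E_i$. So moves change the pull-back of neither. After a finite cover of $D$, the bundle thus becomes trivial and the 1-form becomes zero. This proves (ii). By (f), the bundle comes from a graded projective $\CC[X]$-module, and such a module is free. \hfill$\qed$

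\subsection{Main result}
\label{main-result}

\subsubsection{ }
We now prove the Main Theorem. By Theorem~\ref{anomaly}, each of (i) and (ii) implies (iii).

Assume (iv). The normal bundle of $\tS$ in $T^*\cB$ is trivial. So $ch_2(T_{\tS})$ is the restriction of $\sum_{\alpha>0}\alpha^2\in H^4(\cB,\QQ)$, which vanishes because it is a Weyl group invariant. This gives (ii). For (i), apply the chiral Hamiltonian reduction of \cite{AKM} to chiral differential operators on $\cB\times\CC^m$.

It remains to prove that (iii) implies (iv).

\subsubsection{The map $\psi$ is smooth.}
Let $d\psi^\dagger:\psi^*T_{\tS}\to T_Y$ be the adjoint of $d\psi$ with respect to the two symplectic forms. Put $A=d\psi\circ d\psi^\dagger$. This is a self-adjoint endomorphism of $\psi^*T_{\tS}$ of weight $0$. The coefficients of its characteristic polynomial are therefore constants. Hence $\psi^*T_{\tS}=T'\oplus T''$, an orthogonal sum of subbundles, where $A$ is invertible on $T'$ and nilpotent on $T''$.

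The divisor $E_i$ is the scheme-theoretic preimage of the smooth divisor in $\tS$ swept out by the lines of type $i$. The map $\psi$ sends each $C_i$ isomorphically onto such a line. On both sides the symplectic form identifies the conormal direction of the divisor with the tangent direction of the curve. So $A$ preserves the tangent direction of the line and is nonzero on it.

The restriction of $T_{\tS}$ to the line is the sum of $\cO(2)$, $\cO(-2)$ and a trivial bundle, and the tangent direction is the summand $\cO(2)$. Since $T''$ is a self-dual direct summand, it is trivial on $C_i$. By Lemma~\ref{trivial}(i), $T''$ is trivial on $Y$.

The composite $T_Y\to\psi^*T_{\tS}\to T''$ is thus a collection of 1-forms. By Lemma~\ref{trivial}(ii) it annihilates the general tangent spaces to $Z$. But $Z$ maps finitely onto $\cB_f$, which is Lagrangian in $\tS$. So at some point $T'$ contains a Lagrangian subspace $\Lambda$. At that point $T''\subset\Lambda^\perp=\Lambda\subset T'$, whence $T''=0$.

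Therefore $\psi$ is smooth, and $T_Y=K\oplus d\psi^\dagger(\psi^*T_{\tS})$, where $K=\ker d\psi$ is a symplectic subbundle. Let $2m$ be its rank. By (\ref{splitting}), $K$ is trivial on each $C_i$.

\subsubsection{The linear factor.}
By Lemma~\ref{trivial}(i) there are homogeneous 1-forms $\theta_1,\ldots,\theta_{2m}$ on $Y$ that restrict to a basis of $K^*$. Let $w_r$ be their weights, and let $y\in Z$ be a fixed point. The fiber $F=\psi^{-1}(\psi(y))$ is smooth, $\CC^*$-stable and finite over $X$. So the weights $w_r$ of $T_y^*F=K_y^*$ are positive.

Let $u_r$ be the contraction of $\theta_r$ with the Euler vector field. This field vanishes at $y$, so Cartan's formula gives $du_r=w_r\theta_r$ at $y$. Hence
\[
\Phi=(\psi,u):Y\to\tS\times\CC^{2m}
\]
is \'etale at $y$. Its Jacobian is a homogeneous function that does not vanish at a fixed point, so it is constant. Thus $\Phi$ is \'etale everywhere.

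The set $\Phi^{-1}(\psi(y),0)$ is finite and $\CC^*$-stable, so it lies in $Z$. Suppose that $\xi\in X$ satisfies $x(\xi)=f$ and $u(\xi)=0$. By Lemma~\ref{to-slodowy}, $\pi^{-1}(\xi)$ meets this set, and so $\xi=0$. Therefore the homogeneous map $(x,u):X\to\SSS\times\CC^{2m}$ is finite, and $\Phi$ is proper. Its target is connected and simply connected by (c). Hence $\Phi$ is an isomorphism.

The symplectic space $K_y$ provides a constant symplectic form of weight $\ell$ on $\CC^{2m}$. So $Y$ has two symplectic forms of weight $\ell$: the form $\omega$, and the pull-back of the product form. They differ by an automorphism of $Y$, by Namikawa's equivariant version of Moser's argument \cite{N2}, which runs as follows.

Closed 2-forms of weight $\ell$ make up a finite dimensional space. Their Pfaffians are constant on $Y$, so the nondegenerate ones form a connected open subset. Each of them has a primitive of weight $\ell$, obtained by contraction with the Euler field. Moser's vector fields therefore have weight $0$. They integrate to graded automorphisms of $X$, and these lift to $Y$ because $\pi$ is proper. This proves (iv) and the Main Theorem. \hfill$\qed$

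\subsection{Example: cotangent bundles}
\label{example}

It is conjectured that a smooth projective variety whose cotangent bundle is a conical symplectic resolution must be homogeneous. Our result confirms this for the varieties that carry chiral differential operators.

\begin{cor}
Let $M$ be a smooth projective variety such that $T^*M$, with the scaling action, is a conical symplectic resolution. If $ch_2(M)=0$ in $H^4(M,\QQ)$, then $M$ is a complete flag variety.
\end{cor}

{\em Proof.} We have $ch_2(T^*M)=2ch_2(M)=0$, so the Main Theorem applies, and $\Phi$ identifies $Z=M$ with $\cB_f$. For each $i$ there is a curve $C_i\subset M$. Since $T_Y|_M=T_M\oplus T_M^*$, formula (\ref{splitting}) shows that $T_M|_{C_i}$ is the sum of $\cO(2)$ and a trivial bundle. So the deformations of $C_i$ cover $M$. Thus $\cB_f$ contains every line of simple type that it meets, and $\cB_f=\cB$. \hfill$\qed$

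\begin{thebibliography}{OSWW}
\footnotesize
\bibitem[AW]{AW} M.~Andreatta, J.~Wi\'sniewski, 4-dimensional symplectic contractions, Geom. Dedicata 168 (2014).
\bibitem[AFM]{AFM} T.~Arakawa, A.~Ferrari, S.~M\"oller, Vertex superalgebras for hypertoric varieties and 3d abelian gauge theories, arXiv:2606.24708.
\bibitem[AKM]{AKM} T.~Arakawa, T.~Kuwabara, F.~Malikov, Localization of affine W-algebras, Comm. Math. Phys. 335 (2015).
\bibitem[AKMo]{AKMo} T.~Arakawa, T.~Kuwabara, S.~M\"oller, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $N=4$ symmetry, arXiv:2309.17308.
\bibitem[AB]{AB} M.~Atiyah, R.~Bott, The Yang--Mills equations over Riemann surfaces, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem[BK]{BK} R.~Bezrukavnikov, D.~Kaledin, Fedosov quantization in algebraic context, Mosc. Math. J. 4 (2004).
\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot, B.~Webster, Quantizations of conical symplectic resolutions I, Ast\'erisque 384 (2016).
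\bibitem[Br]{Br} B.~Broer, Line bundles on the cotangent bundle of the flag variety, Invent. Math. 113 (1993).
\bibitem[BN]{BN} D.~Butson, S.~Nair, On the deformation theory of chiral quantizations, arXiv:2606.27341.
\bibitem[CL]{CL} Y.~Chen, N.~C.~Leung, ADE bundles over surfaces with ADE singularities, Int. Math. Res. Not. (2014).
\bibitem[CMS]{CMS} K.~Cho, Y.~Miyaoka, N.~Shepherd-Barron, Characterizations of projective space and applications to complex symplectic manifolds, Adv. Stud. Pure Math. 35 (2002).
\bibitem[CSYZ]{CSYZ} I.~Coman, M.~Shim, M.~Yamazaki, Y.~Zhou, Chiralization of quiver varieties, arXiv:2606.23807.
\bibitem[dJS]{dJS} A.~J.~de Jong, J.~Starr, Divisor classes and the virtual canonical bundle for genus 0 maps, arXiv:math/0602642.
\bibitem[GMS]{GMS} V.~Gorbounov, F.~Malikov, V.~Schechtman, Gerbes of chiral differential operators II, Invent. Math. 155 (2004).
\bibitem[GKPT]{GKPT} D.~Greb, S.~Kebekus, T.~Peternell, B.~Taji, Nonabelian Hodge theory for klt spaces and descent theorems for vector bundles, Compos. Math. 155 (2019).
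\bibitem[HM]{HM} C.~Hacon, J.~McKernan, On Shokurov's rational connectedness conjecture, Duke Math. J. 138 (2007).
\bibitem[Ka]{Ka} D.~Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).
\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, Birational geometry of algebraic varieties, Cambridge University Press, 1998.
\bibitem[Ku]{Ku} T.~Kuwabara, Vertex algebras associated with hypertoric varieties, Int. Math. Res. Not. (2021).
\bibitem[LL]{LL} D.~Li, Y.~Li, Isolated symplectic singularities admitting symplectic resolutions, arXiv:2611.04630.
\bibitem[N1]{N1} Y.~Namikawa, Flops and Poisson deformations of symplectic varieties, Publ. RIMS 44 (2008).
\bibitem[N2]{N2} Y.~Namikawa, Equivalence of symplectic singularities, Kyoto J. Math. 53 (2013).
\bibitem[OSWW]{OSWW} G.~Occhetta, L.~Sol\'a Conde, K.~Watanabe, J.~Wi\'sniewski, Fano manifolds whose elementary contractions are smooth $\PP^1$-fibrations, Ann. Sc. Norm. Super. Pisa 17 (2017).
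\bibitem[Sp]{Sp} N.~Spaltenstein, Classes unipotentes et sous-groupes de Borel, Lecture Notes in Math. 946, 1982.
\bibitem[Ta]{Ta} S.~Takayama, Local simple connectedness of resolutions of log-terminal singularities, Internat. J. Math. 14 (2003).
\bibitem[W]{W} J.~Wierzba, Contractions of symplectic varieties, J. Algebraic Geom. 12 (2003).
\bibitem[WW]{WW} J.~Wierzba, J.~Wi\'sniewski, Small contractions of symplectic 4-folds, Duke Math. J. 120 (2003).
\end{thebibliography}

\end{document}
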